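\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{tcolorbox}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\title{The Computational Price of Minimax Estimation\\ under Convex Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The minimax risk for a Gaussian mean in a convex set $K\subset\RR^n$ is known up to constants.
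The general estimators that attain it are intractable, while least squares is tractable but can lose a factor of order $\sqrt n$.
We determine how much of this loss can be removed by computation.
Among estimators that access $K$ through $Q$ projections, the best worst-case ratio of risk to minimax risk is of order $1+n/(\sqrt n+\log Q)$, for all $n$ and $Q$.
More precisely, over convex sets with minimax risk at most $k$ and offset Gaussian width at most $w$, the optimal risk is of order $k+w^2/(w+\log Q)$.
It is attained by repeatedly refitting least squares to perturbations of its own fitted values and selecting one of the refits on an independent copy of the data.
Under standard hardness assumptions, the gap persists when $K$ is given by an explicit polynomial-time program.
A polynomial-time estimator with ratio $n^{1/2-\epsilon}$ would refute the tensor PCA conjecture, one with ratio $o(n^{1/4})$ would refute the randomized exponential time hypothesis, and one with ratio $O(\log n)$ would give $\mathsf{NP}=\mathsf{RP}$.
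\end{abstract}

\section{Introduction}
\label{sec:intro}

Many regression problems reduce to estimating a vector $\theta$ in a known convex set $K\subset\RR^n$ from one observation
\begin{equation}
\label{eq:model}
Y=\theta+\xi,\qquad \xi\sim\cN(0,I_n).
\end{equation}
Examples include isotonic regression, convex regression, and norm-constrained linear regression with a fixed design.
The statistical theory of this model is essentially complete.
Building on \citet{lecam} and \citet{birge}, \citet{neykov23} expressed the minimax risk of every convex set through its local metric entropy and constructed an estimator that attains it up to a universal constant.

That estimator searches through packings of $K$ at many scales, and it is not tractable.
The usual choice in practice is least squares, which projects $Y$ onto $K$ by solving one convex program.
Least squares is not always minimax optimal \citep{zhang13,chatterjee}, and its risk can exceed the minimax risk by a factor of order $\sqrt n$.
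Efficient and nearly optimal estimators are known for several structured families of sets.
For general $K$, the existence of a tractable optimal estimator was left open by \citet{neykov23} and, to our knowledge, has remained open.
\begin{tcolorbox}[colback=gray!10,colframe=gray!50]
\centering
If least squares over a convex set is easy to compute,\\
is minimax-optimal estimation over that set also easy?
\end{tcolorbox}

One could try to improve least squares by using it many times.
We can add artificial noise to the fitted values, fit again, and repeat with less noise.
Most such chains of refits are no better than the original fit, but a few end much closer to $\theta$, and an independent copy of the data can pick out a good one.
We call this procedure \emph{annealed refitting}.
It leads to three questions:
\begin{enumerate}
\item What risk can be reached with $Q$ least squares fits?
\item Can any other way of querying $K$ do better?
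\item Does it help to see the program that defines $K$?
\end{enumerate}

We take these questions in order.
\begin{itemize}
\item \textbf{An upper bound for every budget (Section~\ref{sec:upper}).}
Annealed refitting has risk at most a constant times $R(K)+W(K)^2/(W(K)+\log Q)$, where $R(K)$ is the minimax risk and $W(K)$ is an offset Gaussian width (Theorem~\ref{thm:upper}).
It needs no knowledge of either quantity, and a version of the bound holds for all compact sets.

\item \textbf{The exact query complexity (Section~\ref{sec:lower}).}
This bound is optimal up to constants, even with linear optimization, separation, and gauge queries in addition to projections (Theorem~\ref{thm:tradeoff}).
In the worst case, no estimator with $\exp(O(\sqrt n))$ queries improves on least squares by more than a constant factor, and minimax optimality takes $\exp(\Theta(n))$ queries (Corollary~\ref{cor:ratio}).

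\item \textbf{Hardness for explicit sets (Section~\ref{sec:explicit}).}
Under the tensor PCA conjecture, the exponent $1/2$ achieved by least squares is optimal among all polynomial-time estimators (Theorem~\ref{thm:tensor}).
A polynomial gap also follows from a worst-case hardness assumption (Theorem~\ref{thm:eth}).
\end{itemize}
The answer to the boxed question is therefore no.
This is unconditional in the query model, and it holds for explicit sets unless $\mathsf{NP}=\mathsf{RP}$.

\section{Related work}
\label{sec:related}

\textbf{Least squares and minimax rates.}
\citet{chatterjee} described the error of least squares through localized Gaussian widths.
\citet{prasadan} studied when its worst-case risk matches the entropy rate of \citet{neykov23}.
They gave many suboptimal examples, including pyramids and solids of revolution, and a general bound on its risk of the form in Proposition~\ref{prop:basic}(c).
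The width that we use is a Gaussian version of the offset complexity of \citet{liang}.
These results concern one particular estimator.
Our lower bounds concern all estimators with a given computational budget.

\textbf{Efficient estimators for structured sets.}
Linear estimators are nearly minimax over orthosymmetric, quadratically convex sets \citep{dlm}.
They are efficiently computable and optimal up to logarithms over ellitopes \citep{jn}.
\citet{zhang13} gave a nearly optimal efficient estimator for linear images of $\ell_1$ balls.
\citet{neykov25} obtained polylogarithmic ratios for certain symmetric type-2 bodies, using a gauge oracle together with further assumptions on the body.
Our hard sets are symmetric and within a factor $\sqrt2$ of an ellipsoid, so type 2 and a gauge oracle alone do not suffice.

\textbf{Oracle lower bounds.}
Hiding a long segment behind a Euclidean ball is a standard way to show that the diameter of a convex body is hard to approximate from queries \citep{brieden}.
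We use this construction, with the difference that the estimator also observes a noisy copy of the hidden endpoint.
Related arguments hide a hypothesis from an empirical risk minimization oracle, in distribution-fixed learning \citep{dughmi} and in transductive online learning \citep{wu}.
Like those works, we compare the algorithm with a reference run in which the hidden part is absent.

\textbf{Statistical--computational gaps.}
Gaps between efficient and optimal procedures are known for sparse principal components \citep{berthet}, submatrix detection \citep{mawu}, and sparse regression \citep{zwj}.
\citet{cj} studied the statistical cost of replacing a constraint by a tractable convex relaxation.
In those problems the natural parameter set is nonconvex and hard to optimize over.
Here the set is convex, projection onto it is easy, and the benchmark is the minimax risk of that same set.

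\section{Annealed refitting}
\label{sec:upper}

We define the query model, record what a single fit achieves, and then give an estimator that benefits from further fits.

\subsection{Setup and preliminaries}

Throughout, $\|\cdot\|$ is the Euclidean norm, $B$ is its unit ball, and logarithms are natural.
The letter $C$ denotes a universal constant that may change between occurrences, and $\asymp$ denotes equality up to universal constant factors.
The noise level in \eqref{eq:model} is known and scaled to one.

Let $\Theta\subset\RR^n$ be nonempty and compact; we reserve the letter $K$ for sets that are also convex.
For a noise level $a>0$, the minimax risk and the \emph{offset width} at $\theta\in\Theta$ are
\begin{align*}
R_a(\Theta)&:=\inf_T\sup_{\theta\in\Theta}\E\|T(\theta+a\xi)-\theta\|^2,\\
W_a(\Theta,\theta)&:=\E\sup_{x\in\Theta}\bigl\{2a\ip{\xi}{x-\theta}-\|x-\theta\|^2\bigr\}.
\end{align*}
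The infimum is over all measurable maps, which may depend on $\Theta$ in any way.
We put $W_a(\Theta):=\sup_{\theta\in\Theta}W_a(\Theta,\theta)$ and omit the subscript when $a=1$.

The \emph{projection oracle} returns a nearest point $\Pi(z)$ of $\Theta$ to any query $z\in\RR^n$, with a measurable rule for ties.
One query is thus one least squares fit.
A \emph{$Q$-query estimator} is a randomized procedure that sees $Y$, makes at most $Q$ adaptive queries, and outputs some $\hat\theta\in\RR^n$.
It has no other access to $\Theta$, and its computation between queries is unrestricted.
An estimator has \emph{ratio} $\rho$ if
\[
\sup_{\theta\in K}\E\|\hat\theta-\theta\|^2\le\rho\,R(K)
\qquad\text{for every compact convex }K\subset\RR^n .
\]

\subsection{A single least squares fit}

\begin{proposition}[Offset width and minimax risk]
\label{prop:basic}
Let $\Theta$ be compact and let $K$ be compact and convex.
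\begin{enumerate}
\item[(a)] For $\theta\in\Theta$ and $0<a\le b$, we have $0\le W_a(\Theta,\theta)\le(a/b)W_b(\Theta,\theta)$ and
\[
\E\|\Pi(\theta+a\xi)-\theta\|^2\le W_{2a}(\Theta,\theta).
\]
\item[(b)] For $\theta\in K$ and $a\ge1$, we have $R_a(K)\le a^2R(K)$ and $W_a(K,\theta)\le a^2W(K,\theta)$.
Moreover, $R(K)\ge\min\{1,\diam(K)^2\}/16$.
\item[(c)] For $\theta\in K$, we have $\E\|\Pi(\theta+\xi)-\theta\|^2\le W(K,\theta)\le12\sqrt{nR(K)}$.
\end{enumerate}
\end{proposition}

Parts (b) and (c) show that least squares has ratio at most $48\sqrt n$.
Part (a) shows that the width bound on its risk shrinks at least linearly with the noise level.
We cannot lower the noise in the data, but we can imitate a less noisy observation with small probability.

\subsection{The estimator and its risk}

Given a budget $Q\ge1$, let $M:=\lfloor\sqrt Q\rfloor$ and proceed as follows.
\begin{enumerate}
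\item \emph{Split.} Draw $\zeta\sim\cN(0,I_n)$, and set $Y':=Y+\zeta$ and $Y'':=Y-\zeta$.
These vectors are independent, each with law $\cN(\theta,2I_n)$.

\item \emph{Refit.} Let $x_0:=\Pi(Y')$.
For $i=1,\dots,M$, start from $x_{i,0}:=x_0$ and compute
\begin{equation}
\label{eq:chain}
x_{i,j}:=\Pi\bigl(x_{i,j-1}+2^{-j}g_{i,j}\bigr),\qquad j=1,\dots,M-1,
\end{equation}
with independent $g_{i,j}\sim\cN(0,I_n)$.
Let $\cC$ be the set of all these points, including $x_0$.

\item \emph{Thin.} For $\varepsilon=1,2,4,\dots$, greedily choose a maximal set $N\subset\cC$ whose pairwise distances exceed $\varepsilon$.
Stop at the first $\varepsilon$ for which
\begin{equation}
\label{eq:stop}
\max_{x\in N}\ \sum_{y\in N}\exp\bigl(-\|x-y\|^2/144\bigr)\le2 .
\end{equation}

\item \emph{Select.} Output a point $\hat\theta\in N$ nearest to $Y''$.
\end{enumerate}
The splitting step is due to \citet{nemirovski}, and selection over a net goes back to \citet{lecam} and \citet{birge}.

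\begin{theorem}[Risk of annealed refitting]
\label{thm:upper}
The estimator above uses at most $Q$ queries and $\mathrm{poly}(n,Q)$ further arithmetic operations.
For every compact $\Theta$ and every $\theta\in\Theta$,
\begin{equation}
\label{eq:upper-general}
\E\|\hat\theta-\theta\|^2\le C\Bigl\{1+R_{12}(\Theta)+\frac{W_6(\Theta,\theta)^2}{W_6(\Theta,\theta)+\log Q}\Bigr\}.
\end{equation}
For every compact convex $K$ and every $\theta\in K$,
\begin{equation}
\label{eq:upper-convex}
\E\|\hat\theta-\theta\|^2\le C\Bigl\{R(K)+\frac{W(K,\theta)^2}{W(K,\theta)+\log Q}\Bigr\}.
\end{equation}
Here $0/0$ is read as $0$.
\end{theorem}

To see where the last term comes from, write $w$ for the width, and suppose that a chain has squared error of order $aw$ when it reaches noise level $a$.
Its next query then behaves like a draw from $\cN(\theta,a^2I_n)$ with probability $\exp(-O(w/a))$, in which case the chain stays on track.
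These exponents form a geometric series, so the whole descent to level $a$ has probability $\exp(-O(w/a))$.
Some chain therefore reaches $a\asymp w/\log Q$, with squared error of order $w^2/\log Q$.
Thinning ensures that selection costs only the minimax risk, however many candidates there are.

\section{Query complexity}
\label{sec:lower}

We now show that Theorem~\ref{thm:upper} cannot be improved.
In the lower bounds we allow a stronger oracle.
On a query $z\ne0$, it returns $\Pi(z)$, a maximizer of $\ip{z}{\cdot}$ over $K$, and the gauge $\inf\{t>0:z\in tK\}$.
On the query $0$ it returns only $\Pi(0)$.
Membership and a separating hyperplane can both be read off from $\Pi(z)$.

\subsection{Hidden segments}

For a unit vector $v$ and $L\ge r>0$, let
\begin{equation}
\label{eq:body}
K_v(r,L):=\conv\bigl(rB\cup\{Lv,-Lv\}\bigr).
\end{equation}

\begin{proposition}[Properties of the hard sets]
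\label{prop:body}
The set $K=K_v(r,L)$ has the following properties.
\begin{enumerate}
\item[(a)] $R(K)\le1+r^2$ and $W(K)\le1+4r\sqrt n$.
\item[(b)] If $z=0$ or $L|\ip zv|<r\|z\|$, then the oracles for $K$ and for $rB$ give the same answer on $z$.
\item[(c)] There is a centered ellipsoid $\mathcal E$ with $K\subset\mathcal E\subset\sqrt2\,K$.
\end{enumerate}
\end{proposition}

By (a), estimation is easy once $v$ is known, whatever the length $L$.
By (b), the oracle reveals nothing about $v$ until the estimator finds a direction whose correlation with $v$ is at least $r/L$.

\subsection{The tradeoff between queries and risk}

Let $\mathcal K(n,k,w)$ be the class of compact convex sets $K\subset\RR^n$ with $R(K)\le k$ and $W(K)\le w$.
By Proposition~\ref{prop:basic}(c), the range $k\le w\le\sqrt{nk}$ covers all pairs of values up to constants.

\begin{theorem}[Optimal risk with $Q$ queries]
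\label{thm:tradeoff}
For $2\le k\le w\le\sqrt{nk}$ and every $Q\ge1$,
\[
\inf_{\hat\theta}\ \sup_{K\in\mathcal K(n,k,w)}\ \sup_{\theta\in K}\ \E\|\hat\theta-\theta\|^2
\ \asymp\ k+\frac{w^2}{w+\log Q},
\]
where the infimum is over $Q$-query estimators.
The upper bound uses only projections.
The lower bound holds for the stronger oracle and for estimators that know $k$ and $w$.
\end{theorem}

The two complexity measures thus have different roles.
The minimax risk $k$ is the limit set by the data, and the width $w$ is the limit for every estimator with $\log Q\le w$.
Reaching the minimax risk requires $\log Q$ of order $w^2/k$ when $w$ is much larger than $k$.

\begin{corollary}[Optimal ratio]
\label{cor:ratio}
For all $n\ge2$ and $Q\ge1$, the infimum of the ratio over $Q$-query estimators is of order
\[
1+\frac{n}{\sqrt n+\log Q}.
\]
\end{corollary}

In particular, even a polylogarithmic ratio requires $\exp(n/\mathrm{polylog}\,n)$ queries.

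\section{Explicit constraint sets}
\label{sec:explicit}

A query lower bound does not rule out an estimator that inspects a description of $K$.
We now give the estimator such a description.

\textbf{Setting.}
An \emph{explicit instance} is a deterministic program $P$ for a symmetric compact convex set $K$ with $B\subset K\subset nB$.
On a rational vector $z$ and an integer $t$, the program returns $\Pi(z)$ to accuracy $2^{-t}$.
Its running time is bounded by a fixed polynomial, of sufficiently large degree, in $n$, $t$, its own length $|P|$, and the bit length of $z$.
Least squares is therefore computable in polynomial time on explicit instances.

A \emph{polynomial-time estimator} is a randomized algorithm that receives $n$, the text of $P$, and $Y$, and runs in time polynomial in $n+|P|$.
It has ratio $\rho(n)$ if its maximal risk is at most $\rho(n)R(K)$ on every explicit instance in dimension $n$.
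Real inputs are read, and Gaussian variables generated, to polynomially many digits.
In our reductions this changes the relevant laws by at most $2^{-n}$ in total variation, and we do not mention it further.

\textbf{Goal.}
We want a program for the set \eqref{eq:body} that does not disclose $v$.
By Proposition~\ref{prop:body}(b), the program needs $v$ only when the query is already correlated with it.
So we look for a hard search problem that becomes easy given \emph{any} weakly correlated hint.

\subsection{An optimal exponent from tensor PCA}

In tensor PCA of order $d$ \citep{richard}, one observes
\begin{equation}
\label{eq:tpca}
A=\lambda v^{\otimes d}+G,
\end{equation}
where $v$ is uniform on $\{\pm n^{-1/2}\}^n$ and $G$ has independent standard normal entries.
Polynomial-time algorithms are known when $\lambda$ exceeds $n^{d/4}$ by a logarithmic factor \citep{hss}.
The following standard conjecture is supported by low-degree lower bounds \citep{kwb}; see \citet{bb} for reductions from a variant of planted clique.

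\begin{conjecture}[Tensor PCA]
\label{conj:tpca}
For every fixed odd $d\ge3$ and $\eta\in(0,1/4)$, no polynomial-time algorithm recovers $v$ from \eqref{eq:tpca} with probability tending to one when $\lambda=n^{d/4-\eta}$.
\end{conjecture}

\begin{theorem}[Optimality of the least squares exponent]
\label{thm:tensor}
If a polynomial-time estimator has ratio $O(n^{1/2-\epsilon})$ for some $\epsilon>0$, then Conjecture~\ref{conj:tpca} is false.
\end{theorem}

The reduction builds both the constraint and the data from the tensor.
One power iteration recovers $v$ from a correlated query, and this gives the program.
A partial trace of an independent copy has exactly the law \eqref{eq:model}, with a mean of length about $n^{1/4-\eta}$, and this gives the observation.
Partial traces were used as initializers for tensor PCA by \citet{anandkumar}.

\subsection{Gaps from worst-case assumptions}

The randomized exponential time hypothesis \citep{ip} states that, for some $\delta>0$, no randomized algorithm decides 3-SAT on $m$ variables in time $2^{\delta m}\mathrm{poly}(m)$.

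\begin{theorem}[Worst-case hardness]
\label{thm:eth}
Suppose that a polynomial-time estimator has ratio $\rho(n)$.
\begin{enumerate}
\item[(a)] If $\rho(n)=O(\log n)$, then $\mathsf{NP}=\mathsf{RP}$.
\item[(b)] If $\rho(n)=o(n^{1/4})$, then the randomized exponential time hypothesis is false.
\end{enumerate}
\end{theorem}

Here $v$ encodes a satisfying assignment, and the program finds it by list decoding.
The idea of encoding witnesses so that a weak approximation determines them is from \citet{kumar}.
The reduction cannot generate the observation $Y$, so it runs the estimator on pure noise, which imitates $Y$ with probability $\exp(-O(L^2))$.

\section{Discussion}
\label{sec:discussion}

\subsection{Finite parameter sets}

The bound \eqref{eq:upper-general} does not need convexity, and the lower bound does not either.
Take $r$ and $L$ as in the proof of Theorem~\ref{thm:tradeoff}, with $L>2r$.
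Let $S$ be a finite subset of the sphere of radius $2r$ with $\conv(S)\supset rB$, and put $\Theta_v:=S\cup\{Lv\}$.
If $z=0$ or $L|\ip zv|<r\|z\|$, then
\[
\max_{x\in S}\bigl\{2\ip zx-\|x\|^2\bigr\}\ge2r\|z\|-4r^2>2L\ip zv-L^2 .
\]
So $\Theta_v$ and $S$ have the same nearest points to $z$.
With lexicographic tie-breaking, the same proof gives risk at least $3L^2/8$.
The calculation in Proposition~\ref{prop:body}(a) gives $R_{12}(\Theta_v)\le144+4r^2$ and $W_6(\Theta_v)\le36+48r\sqrt n$.
Hence the last term in \eqref{eq:upper-general} is also of the optimal order for finite sets.

\subsection{Limitations}

Our lower bounds are worst-case statements over constraint sets.
They show that an efficient and nearly optimal estimator must use structure beyond tractable projection, and they do not say which natural sets have such structure.
The conclusions for explicit sets are conditional.
Under worst-case assumptions we obtain only the exponent $1/4$, and we do not know whether it can be raised to $1/2$.
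Finally, the splitting step uses Gaussian noise of known variance.

\begin{thebibliography}{99}
\small
\bibitem[Anandkumar et al.(2017)]{anandkumar} A.~Anandkumar, Y.~Deng, R.~Ge, and H.~Mobahi. Homotopy analysis for tensor PCA. In \emph{COLT}, 2017.
\bibitem[Ball(1997)]{ball} K.~Ball. An elementary introduction to modern convex geometry. In \emph{Flavors of Geometry}. Cambridge University Press, 1997.
\bibitem[Berthet and Rigollet(2013)]{berthet} Q.~Berthet and P.~Rigollet. Complexity theoretic lower bounds for sparse principal component detection. In \emph{COLT}, 2013.
\bibitem[Birg\'e(1983)]{birge} L.~Birg\'e. Approximation dans les espaces m\'etriques et th\'eorie de l'estimation. \emph{Z. Wahrsch. Verw. Gebiete}, 65, 1983.
\bibitem[Brennan and Bresler(2020)]{bb} M.~Brennan and G.~Bresler. Reducibility and statistical-computational gaps from secret leakage. In \emph{COLT}, 2020.
\bibitem[Brieden et al.(2001)]{brieden} A.~Brieden, P.~Gritzmann, R.~Kannan, V.~Klee, L.~Lov\'asz, and M.~Simonovits. Deterministic and randomized polynomial-time approximation of radii. \emph{Mathematika}, 48, 2001.
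\bibitem[Chandrasekaran and Jordan(2013)]{cj} V.~Chandrasekaran and M.~I. Jordan. Computational and statistical tradeoffs via convex relaxation. \emph{Proc. Natl. Acad. Sci. USA}, 110, 2013.
\bibitem[Chatterjee(2014)]{chatterjee} S.~Chatterjee. A new perspective on least squares under convex constraint. \emph{Ann. Statist.}, 42, 2014.
\bibitem[Donoho et al.(1990)]{dlm} D.~L. Donoho, R.~C. Liu, and B.~MacGibbon. Minimax risk over hyperrectangles, and implications. \emph{Ann. Statist.}, 18, 1990.
\bibitem[Dughmi and Pour(2026)]{dughmi} S.~Dughmi and A.~F. Pour. Relatively smart II: Tractable or semi-supervised instance-optimal learning. arXiv:2609.10886, 2026.
\bibitem[Guruswami and Sudan(1999)]{gs} V.~Guruswami and M.~Sudan. Improved decoding of Reed--Solomon and algebraic-geometry codes. \emph{IEEE Trans. Inform. Theory}, 45, 1999.
\bibitem[Hopkins et al.(2015)]{hss} S.~B. Hopkins, J.~Shi, and D.~Steurer. Tensor principal component analysis via sum-of-squares proofs. In \emph{COLT}, 2015.
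\bibitem[Impagliazzo and Paturi(2001)]{ip} R.~Impagliazzo and R.~Paturi. On the complexity of $k$-SAT. \emph{J. Comput. System Sci.}, 62, 2001.
\bibitem[Juditsky and Nemirovski(2018)]{jn} A.~Juditsky and A.~Nemirovski. Near-optimality of linear recovery in Gaussian observation scheme under $\|\cdot\|_2^2$-loss. \emph{Ann. Statist.}, 46, 2018.
\bibitem[Kumar and Sivakumar(1999)]{kumar} R.~Kumar and D.~Sivakumar. Proofs, codes, and polynomial-time reducibilities. In \emph{IEEE Conference on Computational Complexity}, 1999.
\bibitem[Kunisky et al.(2019)]{kwb} D.~Kunisky, A.~S. Wein, and A.~S. Bandeira. Notes on computational hardness of hypothesis testing: Predictions using the low-degree likelihood ratio. arXiv:1907.11636, 2019.
\bibitem[Le Cam(1973)]{lecam} L.~Le Cam. Convergence of estimates under dimensionality restrictions. \emph{Ann. Statist.}, 1, 1973.
\bibitem[Liang et al.(2015)]{liang} T.~Liang, A.~Rakhlin, and K.~Sridharan. Learning with square loss: Localization through offset Rademacher complexity. In \emph{COLT}, 2015.
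\bibitem[Ma and Wu(2015)]{mawu} Z.~Ma and Y.~Wu. Computational barriers in minimax submatrix detection. \emph{Ann. Statist.}, 43, 2015.
\bibitem[Nemirovski(2000)]{nemirovski} A.~Nemirovski. Topics in non-parametric statistics. In \emph{Lecture Notes in Mathematics} 1738. Springer, 2000.
\bibitem[Neykov(2023)]{neykov23} M.~Neykov. On the minimax rate of the Gaussian sequence model under bounded convex constraints. \emph{IEEE Trans. Inform. Theory}, 69, 2023.
\bibitem[Neykov(2025)]{neykov25} M.~Neykov. Polynomial-time near-optimal estimation over certain type-2 convex bodies. Preprint, 2025.
\bibitem[Prasadan and Neykov(2024)]{prasadan} A.~Prasadan and M.~Neykov. Some facts about the optimality of the LSE in the Gaussian sequence model with convex constraint. Preprint, 2024.
\bibitem[Richard and Montanari(2014)]{richard} E.~Richard and A.~Montanari. A statistical model for tensor PCA. In \emph{NeurIPS}, 2014.
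\bibitem[Valiant and Vazirani(1986)]{vv} L.~G. Valiant and V.~V. Vazirani. NP is as easy as detecting unique solutions. \emph{Theoret. Comput. Sci.}, 47, 1986.
\bibitem[Wu(2026)]{wu} C.~Wu. The complexity of oracle-efficient realizable transductive learning. arXiv:2611.28757, 2026.
\bibitem[Zhang(2013)]{zhang13} L.~Zhang. Nearly optimal minimax estimator for high-dimensional sparse linear regression. \emph{Ann. Statist.}, 41, 2013.
\bibitem[Zhang et al.(2014)]{zwj} Y.~Zhang, M.~J. Wainwright, and M.~I. Jordan. Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. In \emph{COLT}, 2014.
\end{thebibliography}

\clearpage
\appendix
\begin{center}
{\Large\bf Supplement}
\end{center}

The proofs are grouped by the section in which each result is stated.

\section{Proofs in Section~\ref{sec:upper}}

\subsection{Preliminaries}

For fixed $\theta\in\Theta$, write
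\[
\Psi_a(\xi):=\sup_{x\in\Theta}\bigl\{2a\ip{\xi}{x-\theta}-\|x-\theta\|^2\bigr\},
\]
so that $W_a(\Theta,\theta)=\E\Psi_a(\xi)$.
The expression in braces equals $\|a\xi\|^2-\|\theta+a\xi-x\|^2$.
It is therefore maximized at $x=\Pi(\theta+a\xi)$, and it vanishes at $x=\theta$.

We will use the following standard change of measure several times.

\begin{lemma}[Gaussian shift]
\label{lem:shift}
For $x,y\in\RR^n$, $a>0$, and a measurable set $D$,
\[
\PP(x+a\xi\in D)\ge\PP(y+a\xi\in D)^2\exp\bigl(-\|x-y\|^2/a^2\bigr).
\]
The same holds for events that also depend on independent auxiliary randomness.
\end{lemma}

\begin{proof}
The likelihood ratio of $\cN(y,a^2I_n)$ to $\cN(x,a^2I_n)$ has second moment $\exp(\|x-y\|^2/a^2)$ under the latter law.
Apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:basic}}

\textbf{Part (a).}
We have $\Psi_a\ge0$.
For $a\le b$ and any vector $u$,
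\[
2a\ip\xi u-\|u\|^2\le(a/b)\bigl(2b\ip\xi u-\|u\|^2\bigr),
\]
so $\Psi_a\le(a/b)\Psi_b$.
Next let $u=\Pi(\theta+a\xi)-\theta$.
Since $\Psi_a\ge0$, we have $\|u\|^2\le2a\ip\xi u$, and hence
\begin{equation}
\label{eq:basic}
\|\Pi(\theta+a\xi)-\theta\|^2\le4a\ip\xi u-\|u\|^2\le\Psi_{2a}(\xi).
\end{equation}
Taking expectations proves (a).

\textbf{Part (b).}
Fix $\theta_0\in K$ and let $Z=\theta+a\xi$ with $a\ge1$.
The vector $\theta_0+(Z-\theta_0)/a$ has unit noise level, and its mean $\theta_0+(\theta-\theta_0)/a$ lies in $K$.
Estimating this mean and undoing the scaling multiplies the risk by $a^2$, so $R_a(K)\le a^2R(K)$.
Similarly, $\theta+(x-\theta)/a\in K$ for all $x\in K$, which gives $\Psi_a\le a^2\Psi_1$.

The set $K$ contains two points at distance $\Delta=\min\{1,\diam(K)\}$.
The corresponding Gaussian laws are at total variation distance at most $\Delta/2\le1/2$.
Le Cam's two-point bound gives $R(K)\ge(\Delta^2/8)(1-1/2)=\Delta^2/16$.

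\textbf{Part (c).}
Let $X=\Pi(\theta+\xi)$ and $s^2=\E\|X-\theta\|^2$.
The optimality condition for projection onto a convex set gives $\ip{\xi}{X-\theta}\ge\|X-\theta\|^2$.
Therefore
\begin{equation}
\label{eq:W-identity}
W(K,\theta)=2\E\ip{\xi}{X-\theta}-s^2\ge s^2 .
\end{equation}

For the upper bound, fix $k>R(K)$.
By (b), some $K$-valued estimator $T$ has maximal risk at most $9k$ at noise level $3$.
Let $Z=X+3\xi'$, where $\xi'$ is an independent copy of $\xi$.
Conditioning on $\xi$ gives $\E\|T(Z)-X\|^2\le9k$, and so
\begin{equation}
\label{eq:first-piece}
\E\ip{\xi}{X-T(Z)}\le3\sqrt{nk}.
\end{equation}
The law of $(\xi,Z)$ has Kullback--Leibler divergence $s^2/18$ from $\cN(0,I_n)\otimes\cN(\theta,9I_n)$.
Under this product law, the function
\[
f(\xi,Z):=\tfrac13\ip{\xi}{T(Z)-\theta}-\tfrac1{18}\|T(Z)-\theta\|^2
\]
has $\E e^f=1$.
The Donsker--Varadhan inequality thus gives $\E f\le s^2/18$ under the true law.
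Since $\E\|T(Z)-\theta\|^2\le2s^2+18k$, we obtain
\begin{equation}
\label{eq:second-piece}
\E\ip{\xi}{T(Z)-\theta}\le\tfrac16\bigl(s^2+\E\|T(Z)-\theta\|^2\bigr)\le\tfrac12s^2+3k .
\end{equation}
Substituting \eqref{eq:first-piece} and \eqref{eq:second-piece} into \eqref{eq:W-identity} yields $W(K,\theta)\le6\sqrt{nk}+6k$.
Let $k\downarrow R(K)$ and use $R(K)\le n$. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}

\begin{proof}
The estimator makes $1+M(M-1)\le Q$ queries.
Lemma~\ref{lem:select} below shows that thinning stops at some $\varepsilon\le8\sqrt{1+R_{12}(\Theta)}$.
As $R_{12}(\Theta)\le144n$, it takes $O(\log(2n))$ rounds, each of cost polynomial in $n$ and $Q$.

The set $\cC$ is independent of $Y''$.
Applying Lemma~\ref{lem:select} conditionally on $\cC$, and then Lemma~\ref{lem:list}, gives
\[
\E\|\hat\theta-\theta\|^2\le C\Bigl\{1+R_{12}(\Theta)+\frac{w^2}{w+\log M}\Bigr\},
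\qquad w:=\max\{1,W_6(\Theta,\theta)\}.
\]
Since $M\ge\sqrt Q/2$ and $w\ge1$, we have $w+\log M\ge(w+\log Q)/4$.
Replacing $w$ by $W_6(\Theta,\theta)$ changes $w^2/(w+\log Q)$ by at most $1$.
This proves \eqref{eq:upper-general}.

Now let $\Theta=K$ be convex.
The map $w\mapsto w^2/(w+\log Q)$ is increasing, and multiplying its argument by $36$ multiplies it by at most $36^2$.
By Proposition~\ref{prop:basic}(b), we obtain \eqref{eq:upper-convex} with an extra additive constant.
If $\diam(K)\ge1$, then $R(K)\ge1/16$ absorbs this constant.
If $\diam(K)<1$, then $\hat\theta\in K$ gives $\|\hat\theta-\theta\|^2\le\diam(K)^2\le16R(K)$ directly.
\end{proof}

\begin{lemma}[Some refit is close to the mean]
\label{lem:list}
With $w=\max\{1,W_6(\Theta,\theta)\}$,
\[
\E\dist(\theta,\cC)^2\le\frac{450\,w^2}{w+\log M}.
\]
\end{lemma}

\begin{proof}
Write $q=\log M$ and $e_0=\|x_0-\theta\|^2$.
Since $x_0\in\cC$, we always have $\dist(\theta,\cC)^2\le e_0$.

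\emph{The initial fit.}
Let $b=2\sqrt2$.
By \eqref{eq:basic}, $e_0\le\Psi_b(\xi)$, where $\xi$ here denotes the standardized noise in $Y'$.
Proposition~\ref{prop:basic}(a) gives $\E\Psi_b\le(b/6)w\le w/2$.
The function $\Psi_b$ is Lipschitz, with gradient $2b(\Pi(\theta+b\xi)-\theta)$ almost everywhere.
By the Gaussian Poincar\'e inequality and $2b\le6$,
\[
\operatorname{Var}(\Psi_b)\le4b^2\,W_{2b}(\Theta,\theta)\le32w .
\]
Consequently,
\begin{equation}
\label{eq:e0}
\E e_0\le w/2,\qquad \E e_0^2\le33w^2 .
\end{equation}
If $q<30w$, the first bound proves the lemma.
Assume from now on that $q\ge30w$.

\emph{One chain.}
For $a\le1$, Proposition~\ref{prop:basic}(a) gives $\E\|\Pi(\theta+a\xi)-\theta\|^2\le aw/3$.
By Markov's inequality, the set $D_a=\{z:\|\Pi(z)-\theta\|^2\le aw\}$ has probability at least $1/2$ under $\cN(\theta,a^2I_n)$.
Fix a chain $i$ and let $E_j$ be the event $\|x_{i,j}-\theta\|^2\le2^{-j}w$.
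Lemma~\ref{lem:shift}, applied to $D_a$ with $a=2^{-j}$, gives
\[
\PP(E_j\mid x_{i,0},\dots,x_{i,j-1})\ge\tfrac14\exp\bigl(-4^j\|x_{i,j-1}-\theta\|^2\bigr).
\]
For $j=1$ the exponent is $-4e_0$.
For $j\ge2$, it is at least $-2^{j+1}w$ on $E_{j-1}$.
Multiplying these bounds and using $4^{-J}\ge\exp(-2^J)$, we get, for $1\le J\le M-1$,
\begin{equation}
\label{eq:success}
\PP(E_J\mid x_0)\ge4^{-J}\exp\bigl(-4e_0-2^{J+2}w\bigr)\ge\exp\bigl(-4e_0-5\cdot2^Jw\bigr).
\end{equation}

\emph{Many chains.}
Let $J\ge1$ be the largest integer with $15\cdot2^Jw\le q$.
Then $2^{-J}w\le30w^2/q$.
Also $2^J\le M$, so $J\le M-1$.
If $e_0\le q/12$, then \eqref{eq:success} is at least $e^{-2q/3}=M^{-2/3}$.
The $M$ chains are independent given $x_0$, so in this case they all fail with probability at most
\[
\exp(-M^{1/3})\le M^{-1/3}=e^{-q/3}\le3/q .
\]
If they all fail, or if $e_0>q/12$, we bound the squared distance by $e_0$.
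Using $e_0\mathbf 1\{e_0>q/12\}\le12e_0^2/q$ and \eqref{eq:e0},
\[
\E\dist(\theta,\cC)^2\le\frac{30w^2}{q}+\frac3q\,\E e_0+\frac{12}q\,\E e_0^2\le\frac{430w^2}{q}.
\]
Finally, $w+q\le31q/30$.
\end{proof}

\begin{lemma}[Selection at the minimax price]
\label{lem:select}
Let $\cC\subset\Theta$ be a fixed nonempty finite set and let $Y''\sim\cN(\theta,2I_n)$.
Thinning stops at some $\varepsilon\le8\sqrt{1+R_{12}(\Theta)}$, and the selected point satisfies
\[
\E\|\hat\theta-\theta\|^2\le68\dist(\theta,\cC)^2+C\bigl(1+R_{12}(\Theta)\bigr).
\]
\end{lemma}

\begin{proof}
Let $k=1+R_{12}(\Theta)$, and let $T$ have maximal risk at most $k$ at noise level $12$.
Suppose that $\varepsilon\ge4\sqrt k$ and that $N\subset\Theta$ has pairwise distances greater than $\varepsilon$.
The sets $D_y=\{z:\|T(z)-y\|\le\varepsilon/2\}$, for $y\in N$, are disjoint.
Markov's inequality gives $\PP(y+12\xi\in D_y)\ge3/4$.
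By Lemma~\ref{lem:shift}, for every $x$,
\[
1\ge\sum_{y\in N}\PP(x+12\xi\in D_y)\ge\frac9{16}\sum_{y\in N}\exp\bigl(-\|x-y\|^2/144\bigr).
\]
Thus \eqref{eq:stop} holds, and the procedure stops at some $\varepsilon\le8\sqrt k$.

Let $N$ now be the final set, and let $x^\star\in N$ be nearest to $\theta$.
By maximality of $N$,
\[
\Delta:=\|x^\star-\theta\|\le\dist(\theta,\cC)+\varepsilon .
\]
Consider $y\in N$ with $u_y:=\|y-x^\star\|>4\Delta$.
If $\hat\theta=y$, then $\ip{Y''-x^\star}{y-x^\star}\ge u_y^2/2$, and so
\[
\ip{Y''-\theta}{(y-x^\star)/u_y}\ge u_y/2-\Delta\ge u_y/4 .
\]
This has probability at most $\exp(-u_y^2/64)$.
We have $u^2e^{-u^2/64}\le43e^{-u^2/144}$ for all $u$, so \eqref{eq:stop} gives
\[
\E\|\hat\theta-x^\star\|^2\le16\Delta^2+\sum_{y\in N}u_y^2e^{-u_y^2/64}\le16\Delta^2+86 .
\]
Hence $\E\|\hat\theta-\theta\|^2\le34\Delta^2+172$.
The claim follows from $\Delta^2\le2\dist(\theta,\cC)^2+128k$.
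\end{proof}

\section{Proofs in Section~\ref{sec:lower}}

\subsection{Proof of Proposition~\ref{prop:body}}

\textbf{Part (a).}
Every point of $K$ is within distance $r$ of the line $\RR v$.
The estimator $\ip Yv\,v$ therefore has risk at most $1+r^2$.
For $x,\theta\in K$, write $x-\theta=tv+u$ with $u\perp v$ and $\|u\|\le2r$.
Then
\[
2\ip{\xi}{x-\theta}-\|x-\theta\|^2\le2t\ip\xi v-t^2+4r\|\xi\|\le\ip\xi v^2+4r\|\xi\| ,
\]
and the right side has expectation at most $1+4r\sqrt n$.

\textbf{Part (b).}
The case $z=0$ is immediate.
Suppose that $L|\ip zv|<r\|z\|$, and let $x=rz/\|z\|$.
The function $\ip z\cdot$ is strictly smaller than $r\|z\|$ at $\pm Lv$, so $x$ is its unique maximizer over both $K$ and $rB$.
If $\|z\|\le r$, both projections equal $z$.
If $\|z\|>r$, then $z-x$ is a positive multiple of $z$, so $\ip{z-x}{y-x}\le0$ for all $y\in K$, and both projections equal $x$.
Applying this to every positive multiple of $z$ shows that both gauges equal $\|z\|/r$.

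\textbf{Part (c).}
Let $\mathcal E=\{tv+u:u\perp v,\ t^2/L^2+\|u\|^2/r^2\le1\}$.
It contains $rB$ and $\pm Lv$, and hence $K$.
Each of its points has $|t|/L+\|u\|/r\le\sqrt2$ and so lies in $\sqrt2K$. \qed

\subsection{Proof of Theorem~\ref{thm:tradeoff}}

\begin{proof}
The upper bound is \eqref{eq:upper-convex}.
For the lower bound, note first that the assumptions imply $k\le n$.
A ball in a subspace of dimension $\lfloor k\rfloor$ has minimax risk and offset width at most $\lfloor k\rfloor$.
Its minimax risk tends to $\lfloor k\rfloor$ as its radius grows.
Thus the quantity in the theorem is at least $k/2$.

Now put
\[
q=\log Q,\qquad r=\frac{w}{8\sqrt n},\qquad L^2=\frac{w^2}{512(w+q)} .
\]
We have $r^2\le k/64$.
If $L<2r$, then $L^2\le k/16$ and the bound $k/2$ is enough.
Assume that $L\ge2r$, and write $K_v=K_v(r,L)$.
By Proposition~\ref{prop:body}(a), $R(K_v)\le1+k/64\le k$ and $W(K_v)\le1+w/2\le w$.
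So $K_v\in\mathcal K(n,k,w)$ for every unit vector $v$.

Fix a $Q$-query estimator.
Its \emph{reference run} uses the same observation and internal randomness, but has its queries answered by the oracle for $rB$.
Let $z_1,\dots,z_Q$ be the queries of this run, padded with zeros, and let $z_0$ be its output.
These are functions of $Y$ and the internal randomness only.
Define the event
\[
F=\bigl\{L|\ip{z_i}v|\ge r\|z_i\|\text{ for some }0\le i\le Q\text{ with }z_i\ne0\bigr\}.
\]

Let $v$ be uniform on the unit sphere.
Write $\PP_0$ for the law under which $Y=\xi$, and $\PP_1$ for the law under which $Y=Lv+\xi$.
Under $\PP_0$, the $z_i$ are independent of $v$.
For a fixed unit vector $u$ and $0\le t\le1/2$, we have $\PP(\ip uv\ge t)\le e^{-nt^2/2}$ \citep[Lemma~2.2]{ball}.
Since $nr^2/(2L^2)=4(w+q)$,
\[
\PP_0(F)\le2(Q+1)e^{-4(w+q)}\le4e^{-4w}.
\]
Lemma~\ref{lem:shift}, applied conditionally on $v$, and Jensen's inequality give
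\[
\PP_1(F)^2\le e^{L^2}\PP_0(F)\le4e^{-3w}\le\tfrac14 ,
\]
where we used $L^2\le w$ and $w\ge2$.

Outside $F$, Proposition~\ref{prop:body}(b) and induction on the queries show that the run with the oracle for $K_v$ coincides with the reference run.
Its output is then $z_0$, and
\[
\|z_0-Lv\|^2\ge\dist(Lv,\RR z_0)^2\ge L^2-r^2\ge3L^2/4 .
\]
The risk at $\theta=Lv\in K_v$, averaged over $v$, is therefore at least $3L^2/8$.
Combining this with the bound $k/2$ completes the proof.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:ratio}}

\begin{proof}
Consider annealed refitting.
If $\diam(K)<1$, its risk is at most $16R(K)$.
Otherwise $R(K)\ge1/16$, and Proposition~\ref{prop:basic}(c) gives
\[
\frac{W(K)^2}{W(K)+\log Q}\le\frac{144\,nR(K)}{12\sqrt{nR(K)}+\log Q}\le\frac{144\,n}{\sqrt n+\log Q}\,R(K).
\]
The upper bound now follows from \eqref{eq:upper-convex}.
For the lower bound, every ratio is at least $1$, and we apply Theorem~\ref{thm:tradeoff} with $k=2$ and $w=\sqrt{2n}$.
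\end{proof}

\section{Proofs in Section~\ref{sec:explicit}}

\subsection{Preliminaries}

Both reductions use the sets $K_v=K_v(1,L)$ with an integer $3\le L\le n$.
They satisfy $B\subset K_v\subset nB$, and $R(K_v)\le2$ by Proposition~\ref{prop:body}(a).

In both cases $v$ is an integer vector divided by its norm.
When $v$ is known, projection onto $K_v$ is a problem in the plane spanned by $v$ and the query.
The planar section is bounded by two circular arcs and four segments.
Its projection is given by a bounded number of arithmetic operations, comparisons, and square roots, so it can be computed to accuracy $2^{-t}$ in polynomial time.

We also use an elementary implication.
For every $\ell>0$ and unit vector $v$,
\begin{equation}
\label{eq:correlated}
\|z-\ell v\|<\ell/2\quad\Longrightarrow\quad \ip zv>\ell/2>\|z\|/3\ge\|z\|/L .
\end{equation}

When a reduction produces a program that is not a valid instance, we stop the estimator at its polynomial time bound and make no claim about its output.

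\subsection{Proof of Theorem~\ref{thm:tensor}}

\begin{proof}
Fix a rational $\eta$ with $0<\eta<\min\{\epsilon/2,1/4\}$, and an odd $d$ with $(d-2)\eta\ge2$.
Let $A$ be as in \eqref{eq:tpca} with $\lambda=n^{d/4-\eta}$, and let $n$ be large.
We show how to recover $v$.

\emph{Two independent tensors.}
Draw an independent copy $G'$ of $G$, and put $A_\pm=(A\pm G')/\sqrt2$.
Then $A_\pm=\lambda'v^{\otimes d}+G_\pm$, where $\lambda'=\lambda/\sqrt2$ and $G_+,G_-$ are independent standard Gaussian tensors.

\emph{The program.}
Let $\tilde A$ be $A_+$ with its entries rounded to multiples of $n^{-d}$, and let $H=\tilde A-\lambda'v^{\otimes d}$.
The rounding error has Frobenius norm at most $1$.
The supremum of $\ip{G_+}{u_1\otimes\dots\otimes u_d}$ over unit vectors is at most twice its maximum over a $1/(2d)$-net of the sphere, and there is such a net with at most $(1+4d)^n$ points.
A union bound shows that, with probability at least $1-e^{-n}$,
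\begin{equation}
\label{eq:injective}
\sup_{\|u_1\|=\dots=\|u_d\|=1}\ip{H}{u_1\otimes\dots\otimes u_d}\le C_d\sqrt n ,
\end{equation}
where $C_d$ depends only on $d$.
Condition on a pair $(v,A_+)$ for which this holds.

For $z\ne0$, let $y(z)\in\RR^n$ be the contraction of $\tilde A$ with $z/\|z\|$ in its first $d-1$ indices.
By \eqref{eq:injective},
\begin{equation}
\label{eq:power}
\|y(z)-\alpha(z)v\|\le C_d\sqrt n,
\qquad
\alpha(z):=\lambda'\bigl(\ip zv/\|z\|\bigr)^{d-1}\ge0 ,
\end{equation}
where the sign uses that $d-1$ is even.
Set $L=\lceil n^{1/4-\eta}\rceil\le2n^{1/4-\eta}$.
We draw two conclusions from \eqref{eq:power}.
\begin{enumerate}
\item[(i)] If $\|y(z)\|\ge n^2$, then $\sign(y(z))/\sqrt n=v$.
Indeed, $\alpha(z)\ge n^2-C_d\sqrt n$, so every coordinate of $\alpha(z)v$ has absolute value larger than $C_d\sqrt n$.
\item[(ii)] If $L|\ip zv|\ge\|z\|$, then $\|y(z)\|\ge n^2$.
Indeed,
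\[
\alpha(z)\ge\lambda'L^{-(d-1)}\ge2^{-d}n^{1/4+(d-2)\eta}\ge2^{-d}n^{9/4}.
\]
\end{enumerate}
The program $P$ stores $\tilde A$ and $L$.
If $z\ne0$ and $\|y(z)\|\ge n^2$, it computes $u=\sign(y(z))/\sqrt n$ and projects $z$ onto $K_u$.
Otherwise it projects $z$ onto $B$.
The test and the signs can be computed exactly in rational arithmetic.
In the first case $u=v$ by (i).
In the second case, (ii) and Proposition~\ref{prop:body}(b) show that the answer is again the projection onto $K_v$.
So $P$ is an explicit instance for $K_v$.
Its length is polynomial in $n$, and its running time is a fixed polynomial in its length and its input size.

\emph{The observation.}
With $h=(d-1)/2$, define
\[
Y_i:=n^{-h/2}\sum_{j_1,\dots,j_h=1}^n(A_-)_{i,j_1,j_1,\dots,j_h,j_h},\qquad i=1,\dots,n .
\]
Different values of $i$ use disjoint sets of $n^h$ entries, and $\|v\|=1$.
Hence
\[
Y=\ell v+\xi,\qquad \ell=\lambda'n^{-h/2}=n^{1/4-\eta}/\sqrt2\le L ,
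\]
where $\xi\sim\cN(0,I_n)$ is independent of $(v,A_+)$.
This is the model \eqref{eq:model} with $\theta=\ell v\in K_v$.

\emph{Recovery.}
Run the estimator on $(n,P,Y)$.
Since $R(K_v)\le2$, its risk is $O(n^{1/2-\epsilon})$, which is $o(\ell^2)$ because $2\eta<\epsilon$.
With probability tending to one, $\|\hat\theta-\ell v\|<\ell/2$.
On that event, \eqref{eq:correlated}, (ii), and (i) give $\sign(y(\hat\theta))/\sqrt n=v$.
All steps take time polynomial in $n$, contradicting Conjecture~\ref{conj:tpca}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:eth}}

We use two published results.

\emph{Weighted list decoding} \citep{gs}.
Let $p$ be prime, let $1\le m<p$, and let $\mu_{a,b}$ be nonnegative integers indexed by $\mathbb F_p^2$.
In time polynomial in $p$ and $\sum_{a,b}\mu_{a,b}$, one can list all polynomials $f$ over $\mathbb F_p$ of degree at most $m$ that satisfy
\begin{equation}
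\label{eq:gs}
\sum_{a\in\mathbb F_p}\mu_{a,f(a)}>\Bigl(m\sum_{a,b}\mu_{a,b}^2\Bigr)^{1/2}.
\end{equation}

\emph{Isolation} \citep{vv}.
Given a formula $\varphi$ on $m$ variables, one can sample in polynomial time a system of linear equations over $\mathbb F_2$ in the same variables with the following property.
If $\varphi$ is satisfiable, then with probability at least $1/(8m)$ exactly one of its satisfying assignments solves the system.

\begin{proof}
Let $\varphi$ be a 3-CNF formula on $m$ variables, with $m$ large and repeated clauses removed.
Choose a prime $p\in[16m^2,32m^2]$, put $n=p^2$, and index the coordinates of $\RR^n$ by $\mathbb F_p^2$.
Suppose that $L$ is an integer with
\begin{equation}
\label{eq:L}
3\le L\le\sqrt m,\qquad L^2\ge16\rho(n).
\end{equation}
We give a randomized algorithm with one-sided error that decides $\varphi$ in time $e^{L^2}\mathrm{poly}(m)$.

\emph{The code.}
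For $s\in\{0,1\}^m$, let $f_s(x)=\sum_{i=1}^ms_ix^{i-1}$.
Let $v_s$ be the unit vector that equals $p^{-1/2}$ at the coordinates $(a,f_s(a))$, $a\in\mathbb F_p$, and vanishes elsewhere.
Given a rational $z\ne0$, set
\[
\mu_{a,b}=\bigl\lfloor p|z_{a,b}|/\|z\|\bigr\rfloor .
\]
These integers can be computed exactly, and $\sum\mu_{a,b}\le\sum\mu_{a,b}^2\le p^2$.
If $L|\ip z{v_s}|\ge\|z\|$, then
\[
\sum_a\mu_{a,f_s(a)}\ge p\bigl(\sqrt p/L-1\bigr)\ge p(4\sqrt m-1)\ge3p\sqrt m ,
\]
so $f_s$ satisfies \eqref{eq:gs}.
In polynomial time we can therefore compute a list $\mathcal L(z)\subset\{0,1\}^m$ that contains every $s$ with $L|\ip z{v_s}|\ge\|z\|$.
Put $\mathcal L(0)=\emptyset$.

\emph{The program.}
Let $\chi$ be the conjunction of $\varphi$ with a random isolating system.
On a query $z$, the program $P$ computes $\mathcal L(z)$.
If some $s$ in the list satisfies $\chi$, it projects $z$ onto $K_{v_s}$.
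Otherwise it projects $z$ onto $B$.
Suppose that $\chi$ has exactly one solution $s^\star$, and let $v=v_{s^\star}$.
If $s^\star\notin\mathcal L(z)$, then $z=0$ or $L|\ip zv|<\|z\|$.
By Proposition~\ref{prop:body}(b), $P$ is thus an explicit instance for $K_v$.

\emph{Running the estimator on noise.}
Keep the assumption that $\chi$ has one solution.
At $\theta=Lv$, the estimator has risk at most $2\rho(n)\le L^2/8$.
So $\|\hat\theta-Lv\|<L/2$ with probability at least $1/2$ when $Y\sim\cN(Lv,I_n)$.
By Lemma~\ref{lem:shift}, the same event has probability at least $e^{-L^2}/4$ when $Y\sim\cN(0,I_n)$.
On this event, \eqref{eq:correlated} gives $s^\star\in\mathcal L(\hat\theta)$.

One trial of the algorithm samples $\chi$, runs the estimator on $P$ and a fresh $Y\sim\cN(0,I_n)$, and accepts if $\mathcal L(\hat\theta)$ contains a satisfying assignment of $\varphi$.
It never accepts an unsatisfiable formula.
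It accepts a satisfiable one with probability at least $e^{-L^2}/(32m)$.
Repeating it $\lceil64me^{L^2}\rceil$ times raises this probability above $1-e^{-2}$.

\emph{Choice of $L$.}
We have $256m^4\le n\le1024m^4$.
If $\rho(n)=O(\log n)$, then \eqref{eq:L} holds with $L^2=O(\log m)$.
The algorithm then runs in polynomial time, which proves (a).
If $\rho(n)=o(n^{1/4})$, then for every fixed $\delta\in(0,1)$, condition \eqref{eq:L} holds for large $m$ with $L=\lfloor\sqrt{\delta m}\rfloor$.
The running time is $e^{\delta m}\mathrm{poly}(m)$, which proves (b).
\end{proof}

\end{document}
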